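\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ISO}{\operatorname{ISO}}

\title{The sharp dimensional threshold for rigid frameworks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k\ge d\ge 2$ and let $G$ be a graph on $k+1$ vertices. We prove that if a compact set $E\subset\R^d$ has Hausdorff dimension greater than $d-\frac{d-1}{k}$, then the vectors of edge lengths of the $G$-frameworks in $E$ form a set of positive measure, in the dimension given by the number of independent edges of $G$. For every infinitesimally rigid graph this threshold is best possible. In particular, the threshold for congruence classes of triangles in the plane is $\frac32$. The proof uses reflections to turn a problem about rigid motions into an incidence problem for hyperplanes, to which we apply the two-ends Furstenberg estimate of Wang and Wu.
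\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Falconer's distance problem \cite{Fal} asks whether a compact subset of $\R^d$ of Hausdorff dimension greater than $\frac d2$ must determine a set of distances of positive Lebesgue measure. After many partial results, among them those of Wolff \cite{W99}, Du and Zhang \cite{DZ}, and Guth, Iosevich, Ou and Wang \cite{GIOW}, an affirmative answer was recently announced by OpenAI \cite{OAI}; see also \cite{BIY} and \cite{ILLLR}.

The same question can be asked about configurations of $k+1$ points. Greenleaf, Iosevich, Liu and Palsson \cite{GILP} showed that, for $k\le d$, the congruence classes of $k$-simplices in $E$ have positive measure when $\dim E>d-\frac{d-1}{k+1}$, and that $\dim E>\frac85$ suffices for triangles in the plane. In the latter case an example of Erdo\u gan and Iosevich, recorded in \cite{GILP}, rules out any threshold below $\frac32$. Chatzikonstantinou, Iosevich, Mkrtchyan and Pakianathan \cite{CIMP} extended the problem to frameworks of arbitrary graphs. Their main theorem gives the threshold $d-\frac1{k+1}$, and they showed that for rigid graphs it cannot be lowered past $d-\binom d2/k$. Both papers rest on the decay of spherical averages of Fourier transforms. With the estimates of \cite{W99} and \cite{DZ}, this method yields the condition
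\begin{equation}\label{old}
\dim E>d-\frac{d-1}{k+1-\frac1d}\,,
\end{equation}
which to our knowledge is the best available for rigid graphs with $k\ge d$. Recent progress has been in other regimes. Pham, Shen and Xue \cite{PSX} obtained the threshold $d-1$ for simplices with $k=d-1\ge2$, and Borges, Foster, Ou, Palsson and Romero Acosta \cite{BFOPR} studied graphs with pinned vertices.

In this paper we find the exact threshold for all rigid graphs with $k\ge d$, in every dimension. It equals $d-\frac{d-1}{k}$. Sufficiency is proved for arbitrary graphs in Theorems \ref{main1} and \ref{main2}, and necessity is Theorem \ref{sharp}. We also obtain the sharp lower bound for the dimension of the set of frameworks when $\dim E$ lies between $d-1+\frac1d$ and the threshold.

As in \cite{GILP} and \cite{CIMP}, which adapt the approach of Elekes and Sharir \cite{ES} and of Guth and Katz \cite{GK}, the task is to bound the $(k+1)$-st moment of the overlap between $E$ and its image under a rigid motion $h$. Those papers interpolate between the second moment and the supremum. We estimate the higher moment directly, starting from the following observation. If $R_H$ is the reflection in a hyperplane $H$, then $h$ and $\sigma=hR_H$ agree on $H$. The overlap at $h$ can therefore be recovered from the slices $E\cap\sigma^{-1}E\cap H$ by averaging over $H$. After integrating in $h$ we may hold $\sigma$ fixed instead, and what remains is to count the hyperplanes that are rich in points of the single set $E\cap\sigma^{-1}E$. This we do by slicing down to the plane and applying a theorem of Wang and Wu \cite{WW}, which builds on the solution of the Furstenberg set problem by Orponen and Shmerkin \cite{OS} and Ren and Wang \cite{RW}, and on the work of Demeter and Wang \cite{DW}. That theorem, stated below as Theorem \ref{wangwu}, is the only deep result we use. In particular, nothing here depends on \cite{OAI}.

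\section{Definitions and statements of results}

Throughout, $d\ge2$ and $G$ is a graph with vertex set $\{1,\dots,k+1\}$ and $m\ge1$ edges. We write $\dim$ for Hausdorff dimension, $\mathcal H^s$ for Hausdorff measure, and $\mathcal L^n$ or $|\cdot|$ for Lebesgue measure. The total mass of a measure $\mu$ is $\|\mu\|$. Balls are closed, $B=B(0,1)$, and $S^\rho$ is the closed $\rho$-neighborhood of a set $S$. The family of dyadic cubes of side $w$ is denoted by $\mathcal D_w$.

The letter $\delta$ stands for a small dyadic number. We write $X\lesssim Y$ if $X\le CY$, where $C$ depends only on fixed parameters and never on $\delta$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. We write $X\lessapprox Y$ if $X\le C_\epsilon\delta^{-\epsilon}Y$ for every $\epsilon>0$.

\begin{definition}
For $\bm x=(x^1,\dots,x^{k+1})\in\R^{d(k+1)}$ let
$$f_G(\bm x)=\big(|x^i-x^j|\big)_{ij\in G}\in\R^m .$$
The \emph{set of $G$-distances} of $E\subset\R^d$ is $\Delta(G,E^{k+1})=f_G(E^{k+1})$.
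\end{definition}

\begin{definition}
The \emph{rank} $\rk G$ of $G$ in $\R^d$ is the largest rank attained by the derivative of the map $\bm x\mapsto(|x^i-x^j|^2)_{ij\in G}$. For $k\ge d$, the graph is \emph{infinitesimally rigid} in $\R^d$ if $\rk G=dk-\binom d2$. It is \emph{minimally infinitesimally rigid} if in addition $m=\rk G$.
\end{definition}

\begin{remark}
These notions agree with those of \cite{CIMP}, where $\rk G$ appears as the size of a maximally independent set of edges. The complete graph is infinitesimally rigid, and its $G$-distances are the congruence classes of $(k+1)$-tuples.
\end{remark}

A measure $\mu$ is \emph{$s$-Frostman} if $\mu(B(x,r))\lesssim r^s$ for all $x$ and $r$. We write the elements of the isometry group $\ISO(d)$ as $hx=gx+z$ with $g\in O(d)$ and $z\in\R^d$. If $dg$ is the Haar probability measure on $O(d)$, then $dh=dg\,dz$ is invariant under left and right translations.

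\begin{definition}
Given finite measures $\mu,\mu'$ on $\R^d$ and $g\in O(d)$, let $\nu_g$ be the image of $\mu\times\mu'$ under $(x,x')\mapsto x'-gx$.
\end{definition}

\subsection{Statements of results}

\begin{theorem}\label{main1}
Let $k\ge d\ge2$ and let $G$ be minimally infinitesimally rigid in $\R^d$. If $E\subset\R^d$ is compact and
$$\dim E>s_k:=d-\frac{d-1}{k}\,,$$
then $\mathcal L^m(\Delta(G,E^{k+1}))>0$.
\end{theorem}

This is a special case of the following result.

\begin{theorem}\label{main2}
Let $k\ge d\ge2$ and let $G$ be any graph on $k+1$ vertices. If $E\subset\R^d$ is compact and $\dim E>s_k$, then
$$\dim\Delta(G,E^{k+1})=\rk G\qquad\text{and}\qquad\mathcal H^{\rk G}\big(\Delta(G,E^{k+1})\big)>0 .$$
\end{theorem}

\begin{remark}
The table compares the thresholds in the first few cases.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|}
\hline
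 & $d-\frac1{k+1}$ & \eqref{old} & $s_k$\\
\hline
three points in $\R^2$ & $5/3$ & $8/5$ & $3/2$\\
four points in $\R^2$ & $7/4$ & $12/7$ & $5/3$\\
four points in $\R^3$ & $11/4$ & $27/11$ & $7/3$\\
five points in $\R^3$ & $14/5$ & $18/7$ & $5/2$\\
\hline
\end{tabular}
\end{center}
\end{remark}

Below the threshold there is a bound on the dimension.

\begin{theorem}\label{main3}
Let $k>d\ge2$, let $G$ be any graph on $k+1$ vertices, and let $E\subset\R^d$ be compact with $d-1+\frac1d<\dim E\le s_k$. Then
$$\dim\Delta(G,E^{k+1})\ge\rk G-k(s_k-\dim E).$$
If $G$ is infinitesimally rigid, the right-hand side equals $k\dim E-\binom{d-1}2$.
\end{theorem}

All three theorems are consequences of one estimate.

\begin{theorem}\label{moments}
Let $d\ge2$ and $d-1+\frac1d<s_0<d$. Let $\mu,\mu'$ be compactly supported $s_0$-Frostman measures on $\R^d$. Then $\nu_g$ has a density for almost every $g$, and
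$$\int_{O(d)}\int_{\R^d}\nu_g(z)^q\,dz\,dg<\infty\qquad\text{whenever}\quad 2\le q<1+\frac{d-1}{d-s_0}\,.$$
\end{theorem}

For rigid graphs the bounds in Theorems \ref{main1}, \ref{main2} and \ref{main3} cannot be improved.

\begin{theorem}\label{sharp}
Let $d\ge2$ and $d-1<s<d$. There is a compact set $E\subset\R^d$ with $\dim E=s$ such that, for every $k\ge d$ and every graph $G$ on $k+1$ vertices,
$$\mathcal H^{ks-\binom{d-1}2}\big(\Delta(G,E^{k+1})\big)=0 .$$
In particular, if $s=s_k$ and $G$ is infinitesimally rigid, then $\mathcal H^{\rk G}(\Delta(G,E^{k+1}))=0$.
\end{theorem}

\begin{remark}
When $d\ge3$ this improves the necessary condition in \cite{CIMP}. We make no claim of optimality for graphs that are not rigid. For trees, for instance, much lower thresholds are known.
\end{remark}

\section{Graph distances and rigid motions}

\subsection{Introduction}
Given measures $\mu,\mu'$ and a motion $hx=gx+z$, define the \emph{overlap} at scale $\delta$ by
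\begin{equation}\label{overlap}
F_\delta(h)=\delta^{-d}(\mu\times\mu')\{(x,x'):|hx-x'|\le\delta\}=\delta^{-d}\nu_g(B(z,\delta)).
\end{equation}
We first recall how its moments control frameworks. Let $\mu=\mu'$ be a probability measure on $E$, and let $\Lambda$ be the image of $dg\times\mu^{k+1}$ under
$$(g,\bm x)\mapsto\big(g(x^2-x^1),\dots,g(x^{k+1}-x^1)\big)\in\R^{dk}.$$
Let $\mathcal C$ be the image of $O(d)\times E^{k+1}$ under the same map. This compact set carries $\Lambda$, and
$$\Delta(G,E^{k+1})=\{f_G(0,\bm u):\bm u\in\mathcal C\}.$$
The next lemma is a form of the reduction used in \cite{GILP} and \cite{CIMP}.

\begin{lemma}\label{pairs}
We have
$$(\Lambda\times\Lambda)\{(\bm u,\bm v):|\bm u-\bm v|\le\delta\}\lesssim\delta^{dk}\int F_{2\delta}(h)^{k+1}\,dh .$$
\end{lemma}

\begin{proof}
Choose $g,\bm x,\bm y$ independently, with laws $dg$, $\mu^{k+1}$ and $\mu^{k+1}$, and put $z^i=y^i-gx^i$. By the invariance of $dg$, the left-hand side is at most the probability that $|z^i-z^1|\le\delta$ for all $i$. On this event all the $z^i$ lie in $B(z,2\delta)$, for every $z\in B(z^1,\delta)$. Given $g$, the $z^i$ are independent with law $\nu_g$. The probability is therefore
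$$\lesssim\delta^{-d}\iint\nu_g(B(z,2\delta))^{k+1}\,dz\,dg,$$
and the lemma follows from \eqref{overlap}.
\end{proof}

\subsection{The proof of the dimensional threshold}
Here we deduce Theorems \ref{main1}, \ref{main2} and \ref{main3} from Theorem \ref{moments}.

Put $n=\rk G$. By translation invariance, the derivative of the squared edge lengths of $(0,\bm u)$ with respect to $\bm u$ has an $n\times n$ minor that does not vanish identically. Let $Z\subset\R^{dk}$ be the proper algebraic set on which this minor vanishes or two of the points of $(0,\bm u)$ coincide. By the inverse function theorem, $\R^{dk}\setminus Z$ is covered by countably many smooth charts in which the first $n$ coordinates are edge lengths. Hence
\begin{align}
\mathcal L^{dk}(\mathcal C)>0\quad&\Longrightarrow\quad\mathcal H^n(\Delta(G,E^{k+1}))>0,\label{chart1}\\
\dim\Delta(G,E^{k+1})&\ge\dim(\mathcal C\setminus Z)-(dk-n).\label{chart2}
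\end{align}
Indeed, in each chart $\mathcal C$ is contained in the product of $\R^{dk-n}$ with a coordinate projection of $\Delta(G,E^{k+1})$ to $\R^n$.

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Choose $s_k<s_0<\dim E$ and an $s_0$-Frostman probability measure $\mu$ on $E$. Since $k\ge d$ we have $s_0>d-1+\frac1d$, and since $s_0>s_k$ we may take $q=k+1$ in Theorem \ref{moments}. Thus $\|F_\delta\|_{k+1}\lesssim1$. By Lemma \ref{pairs}, the functions $\bm u\mapsto\delta^{-dk}\Lambda(B(\bm u,\delta))$ are bounded in $L^2$ uniformly in $\delta$. So $\Lambda$ has an $L^2$ density, $\mathcal L^{dk}(\mathcal C)>0$, and \eqref{chart1} applies. Finally, $\dim\Delta(G,E^{k+1})\le n$, because $f_G(\R^{d(k+1)})$ is a semialgebraic set of dimension $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Choose $d-1+\frac1d<s_0<\dim E$ and an $s_0$-Frostman probability measure $\mu$ on $E$. Every $q$ allowed in Theorem \ref{moments} is now less than $k+1$. Since $\|F_\delta\|_q\lesssim1$ and $F_\delta\lesssim\delta^{s_0-d}$, Lemma \ref{pairs} gives
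$$(\Lambda\times\Lambda)\{|\bm u-\bm v|\le\delta\}\lesssim\delta^{ks_0+(q-1)(d-s_0)}.$$
Letting $q$ tend to its upper limit, we see that $\Lambda$ has finite $t$-energy for every $t<ks_0+d-1$.

As $s_0>d-1$, the measure $\mu$ vanishes on the zero set of every nonzero polynomial. By Fubini's theorem and induction the same is true of $\mu^{k+1}$, so $\Lambda(Z)=0$. Therefore $\dim(\mathcal C\setminus Z)\ge ks_0+d-1$. Now use \eqref{chart2} and let $s_0\to\dim E$.
\end{proof}

\subsection{From rigid motions to hyperplanes}\label{secreflect}
From here to the end of Section \ref{secgeom} we fix $s$ with $d-1+\frac1d<s<s_0$, and we set
\begin{equation}\label{params}
\kappa=d-s,\qquad\alpha=1-\kappa,\qquad\beta=2\min\{\alpha,\kappa\},\qquad p=1+\frac{d-1}{\kappa}\,.
\end{equation}
Note that $\frac1d<\alpha<1$, $p>d+1$ and $2s>d+1$.

Write $x=(\bar x,x_d)\in\R^{d-1}\times\R$. We identify the hyperplane $\{x_d=a\cdot\bar x+b\}$ with the point $(a,b)$, and work with the family
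$$\Omega=[0,1)^{d-1}\times[-2d,2d),\qquad dH=da\,db .$$
For $x\in B$, the set $\Omega_x=\{H\in\Omega:x\in H^\delta\}$ has measure $\approx\delta$.

\begin{definition}\label{defgood}
Let $\omega$ be a finite measure on $B$ and let $H$ be a hyperplane. The pair $(x,H)$ is \emph{$A$-good} for $\omega$ at scale $\delta$ if $x\in B\cap H^\delta$ and
\begin{equation}\label{good}
\omega\big(B(x,r)\cap H^\rho\big)\le A\,r^{s-1}\rho^{\alpha}\qquad\text{for all dyadic }\delta\le\rho\le r.
\end{equation}
\end{definition}

It suffices to check \eqref{good} for $r\le4$. With $A$ multiplied by a constant, it extends to all real $\delta\le\rho\le r$. Since $B(x,r)\subset H^{2r}$, it also gives
\begin{equation}\label{goodball}
\omega(B(x,r))\lesssim A\,r^{s-1+\alpha}\qquad(r\ge\delta).
\end{equation}

Fix $0<\eta<\frac14$ and put $\bar\delta=\delta^{1-\eta}$. Implicit constants may depend on $\eta$, and $\delta$ is small in terms of $\eta$. For $H\in\Omega$ define
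$$T\omega(H)=\delta^{-1}\omega\{x:(x,H)\text{ is $A$-good for }\omega\},\qquad U\omega(H)=\bar\delta^{-1}\omega(H^{\bar\delta}).$$
Let $S\omega(H)=T\omega(H)$ if $U\omega(H)\le\delta^{\eta^2}T\omega(H)$, and let $S\omega(H)=0$ otherwise. Thus
\begin{equation}\label{split}
T\omega\le S\omega+\delta^{-\eta^2}U\omega .
\end{equation}
The function $S\omega$ sees only those hyperplanes that are much richer at scale $\delta$ than at scale $\bar\delta$. The following estimate is proved in Section \ref{secrich}.

\begin{proposition}\label{rich}
For every finite measure $\omega$ on $B$ and every $A>0$,
$$\|S\omega\|_{L^p(\Omega)}\lesssim\delta^{-2\eta}A .$$
\end{proposition}

Let $\mu,\mu'$ be measures on $B$. We shall apply the proposition to the measures
$$\omega_h(X)=\delta^{-d}(\mu\times\mu')\{(y,y'):y\in X,\ |hy-y'|\le3\delta\},\qquad h\in\ISO(d),$$
which are discretized versions of Mattila's intersection measures \cite{Mat}. To produce good pairs for them we need some control of pinned distances. Let $\pi^x(y)=|x-y|^2$. For dyadic $w\le u$ put
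$$\mathcal E_\mu(x;u,w)=\sum_{Q\in\mathcal D_w,\ Q\cap B(x,u)\ne\emptyset}\big\|\pi^x_*(\mu|_Q)\big\|_{L^2(\R)}^2,$$
where a measure without an $L^2$ density has infinite norm.

\begin{definition}
A measure $\mu$ on $B$ with $\|\mu\|\le1$ is \emph{$K$-tame} if, for $\mu$-almost every $x$, we have $\mathcal E_\mu(x;u,w)\le K(uw)^{s-1}$ for all dyadic $w\le u$.
\end{definition}

\begin{lemma}\label{tame}
There is $K=K(d,s,s_0)$ with the following property. Every measure $\mu$ on $B$ satisfying $\mu(B(x,r))\le r^{s_0}$ for all $x$ and $r$ can be written as $\mu=\sum_{j\ge0}\mu_j$, where $\mu_j$ is $K$-tame and $\|\mu_j\|\le2^{-j}$.
\end{lemma}

The proof is in Section \ref{secpinned}. We now come to the main step. Families of the form $\{\sigma R_H\}_H$ are familiar in the discrete planar problem, where they appear as planes in the Elekes--Sharir parametrization \cite{ES}, \cite{GK}. Here we average over all of them.

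\begin{lemma}\label{reflect}
Let $\mu,\mu'$ be $K$-tame and let $A=C\log^2(1/\delta)$, with $C=C(d,s,K)$ sufficiently large. Then, for every $h\in\ISO(d)$,
\begin{align}
F_\delta(h)&\lesssim\int_\Omega T\omega_{hR_H}(H)\,dH,\label{reflect1}\\
\int_\Omega U\omega_{hR_H}(H)\,dH&\lesssim\sum_{\delta\le w\le10\bar\delta}\frac{w}{\bar\delta}\,F_w(h),\label{reflect2}
\end{align}
where the sum runs over dyadic $w$.
\end{lemma}

\begin{proof}
We begin with two elementary bounds. Let $x,y,z\in\R^d$. Let $u$ and $w$ be the least dyadic numbers with $u\ge\max\{|x-y|,\delta\}$ and $w\ge\max\{|y-z|,\delta\}$. Then
\begin{align}
|\{H\in\Omega:|R_Hy-z|\le3\delta\}|&\lesssim\delta^dw^{1-d},\label{geo1}\\
|\{H\in\Omega_x:|R_Hy-z|\le3\delta\}|&\lesssim\delta^dw^{2-d}u^{-1}.\label{geo2}
\end{align}
To see this, describe $H$ by a unit normal $\theta$ and an offset; $dH$ is dominated by a multiple of the product measure in these variables. Suppose that $|R_Hy-z|\le3\delta$. Since $y-R_Hy$ is parallel to $\theta$, the normal lies in one of two caps of radius $O(\delta/w)$. The midpoint $c=\frac12(y+z)$ lies in $H^{2\delta}$, so for each $\theta$ the offset is confined to an interval of length $O(\delta)$. This proves \eqref{geo1}, and also \eqref{geo2} when $u\le4w$. If $u>4w$, then $|c-x|\gtrsim u$. For $H\in\Omega_x$ we have $|(c-x)\cdot\theta|\le3\delta$, so $\theta$ also lies within $O(\delta/u)$ of a fixed equator. This leaves a set of normals of measure $\lesssim(\delta/w)^{d-2}\delta/u$, and \eqref{geo2} follows.

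By Fubini's theorem, the left-hand side of \eqref{reflect2} equals
$$\bar\delta^{-1}\delta^{-d}\iint\big|\{H\in\Omega:y\in H^{\bar\delta},\ |R_Hy-h^{-1}y'|\le3\delta\}\big|\,d\mu(y)\,d\mu'(y').$$
The integrand vanishes unless $|hy-y'|\le5\bar\delta$. The pairs with $|hy-y'|\le w$ have measure $w^dF_w(h)$. So \eqref{reflect2} follows from \eqref{geo1} with $z=h^{-1}y'$.

To prove \eqref{reflect1}, fix $x,x'\in B$ with $|hx-x'|\le\delta$, such that the tameness inequalities hold for $\mu$ at $x$ and for $\mu'$ at $x'$. We claim that
\begin{equation}\label{firstmoment}
\int_{\Omega_x}\omega_{hR_H}\big(B(x,r)\cap H^\rho\big)\,dH\lesssim\delta\,r^{s-1}\rho^\alpha\qquad(\delta\le\rho\le r).
\end{equation}
With $z=h^{-1}y'$, the left-hand side is
\begin{equation}\label{expanded}
\delta^{-d}\iint_{|y-x|\le r}\big|\{H\in\Omega_x:y\in H^\rho,\ |R_Hy-z|\le3\delta\}\big|\,d\mu(y)\,d\mu'(y').
\end{equation}
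Sort the pairs $(y,y')$ for which such a hyperplane $H$ exists according to the values of $u$ and $w$. For these pairs $|y-z|\le5\rho$ and $|y-z|\le2|y-x|+5\delta$, so
$$u\lesssim r,\qquad w\lesssim\min\{\rho,u\}.$$
The isometry $hR_H$ sends $x$ and $y$ to within $3\delta$ of $x'$ and $y'$, respectively. Thus $|x-y|$ and $|x'-y'|$ differ by at most $6\delta$, and
$$|\pi^x(y)-\pi^{x'}(y')|\lesssim\delta u .$$
Let $Q,Q'\in\mathcal D_w$ contain $y$ and $y'$. These cubes meet $B(x,O(u))$ and $B(x',O(u))$, respectively, and $\dist(hQ,Q')\le w$. The last condition pairs each $Q$ with $O(1)$ cubes $Q'$, and conversely. By the inequalities of Young and Cauchy--Schwarz, and by tameness, the pairs with given $u$ and $w$ have measure
$$\lesssim\delta u\sum_{(Q,Q')}\|\pi^x_*(\mu|_Q)\|_2\,\|\pi^{x'}_*(\mu'|_{Q'})\|_2\lesssim\delta u\,(uw)^{s-1}.$$
By \eqref{geo2}, they contribute $\lesssim\delta u^{s-1}w^{s+1-d}=\delta u^{s-1}w^\alpha$ to \eqref{expanded}. Summing over $u$ and $w$ gives \eqref{firstmoment}.

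There are $O(\log^2(1/\delta))$ dyadic pairs $\delta\le\rho\le r\le4$, and $|\Omega_x|\approx\delta$. By \eqref{firstmoment} and Chebyshev's inequality, the pair $(x,H)$ is $A$-good for $\omega_{hR_H}$ for at least half of the hyperplanes $H\in\Omega_x$. Every $H\in\Omega_x$ satisfies $|hR_Hx-x'|\le3\delta$. Now the right-hand side of \eqref{reflect1} equals
$$\delta^{-d-1}\iint\big|\{H:(x,H)\text{ is $A$-good for }\omega_{hR_H},\ |hR_Hx-x'|\le3\delta\}\big|\,d\mu(x)\,d\mu'(x'),$$
and we have shown that the integrand is $\gtrsim\delta$ for almost every pair with $|hx-x'|\le\delta$.
\end{proof}

\subsection{The moments of the measure \texorpdfstring{$\nu_g$}{nu g}}

\begin{proof}[Proof of Theorem \ref{moments}]
Given $q$, choose $s$ so close to $s_0$ that $q<p$. After a dilation and multiplication by constants, both measures satisfy the hypothesis of Lemma \ref{tame}. Norms in this proof are taken over $\ISO(d)$. We first show that
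\begin{equation}\label{withloss}
\|F_\delta\|_p\lessapprox1 .
\end{equation}

Suppose for the moment that $\mu$ and $\mu'$ are $K$-tame. We use H\"older's inequality, the invariance of $dh$ under $h\mapsto hR_H$, and Proposition \ref{rich}. Since $\omega_h=0$ unless $|h(0)|\le5$, they give
\begin{align*}
\int\Big(\int_\Omega S\omega_{hR_H}(H)\,dH\Big)^pdh&\lesssim\int_\Omega\int S\omega_{hR_H}(H)^p\,dh\,dH\\
&=\int\int_\Omega S\omega_h(H)^p\,dH\,dh\lesssim\delta^{-3\eta p}.
\end{align*}
Combining this with \eqref{split} and Lemma \ref{reflect}, we obtain
$$\|F_\delta\|_p\lesssim\delta^{-3\eta}+\delta^{-\eta^2}\sum_{\delta\le w\le10\bar\delta}\frac w{\bar\delta}\,\|F_w\|_p .$$
Let $D(\delta)$ be the maximum of $w^{3\eta}\|F_w\|_p$ over dyadic $w\in[\delta,1]$. It is finite, by the trivial bound
\begin{equation}\label{trivial}
\|F_w\|_p\lesssim w^{-d}\|\mu\|\,\|\mu'\| .
\end{equation}
As $3\eta<1$, the sum over $w$ is $\lesssim\bar\delta^{-3\eta}D(\delta)$. Hence
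$$\delta^{3\eta}\|F_\delta\|_p\le C+C\delta^{2\eta^2}D(\delta)\le C+\tfrac12D(\delta)$$
for all $\delta$ below a fixed $\delta_0$. Scales above $\delta_0$ are covered by \eqref{trivial}. Since $D$ is monotone, it follows that $D(\delta)\le C'+\frac12D(\delta)$. Thus $\|F_\delta\|_p\lesssim\delta^{-3\eta}$, uniformly over pairs of $K$-tame measures.

In general, decompose $\mu$ and $\mu'$ by Lemma \ref{tame}. The overlap is bilinear, so the tame case and \eqref{trivial} give
$$\|F_\delta\|_p\lesssim\sum_{i,j\ge0}\min\{\delta^{-3\eta},\delta^{-d}2^{-i-j}\}\lesssim\delta^{-4\eta}.$$
Since $\eta$ is arbitrary, \eqref{withloss} follows.

It remains to remove the loss. Let $\phi\ge0$ be a smooth function supported in $B$ with $\int\phi=1$. Put $\phi_j=2^{jd}\phi(2^j\,\cdot)$ and $f_j(g,z)=\phi_j*\nu_g(z)$. Then $f_j\lesssim F_{2^{-j}}$, so $\|f_j\|_p\le C_\epsilon2^{\epsilon j}$ for every $\epsilon>0$. Both measures have finite $s$-energy, and therefore
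$$\int|\widehat{\mu'}(\xi)|^2(1+|\xi|)^{s-d}\,d\xi<\infty,\qquad\int_{O(d)}|\widehat\mu(g^{-1}\xi)|^2\,dg\lesssim(1+|\xi|)^{1-s}.$$
The second bound is Sj\"olin's estimate for spherical averages \cite{Sj}; see also \cite{Mat}. Let $c=\min\{1,2s-d-1\}>0$. Since $|\widehat\phi_{j+1}(\xi)-\widehat\phi_j(\xi)|^2\lesssim(2^{-j}|\xi|)^c$, Plancherel's theorem yields
$$\|f_{j+1}-f_j\|_2^2\lesssim2^{-jc}\int|\widehat{\mu'}(\xi)|^2(1+|\xi|)^{c+1-s}\,d\xi\lesssim2^{-jc}.$$
By H\"older's inequality, $\|f_{j+1}-f_j\|_q$ decays geometrically. So $f_j$ converges in $L^q$, and for almost every $g$ the limit is a density for $\nu_g$.
\end{proof}

It remains to prove Proposition \ref{rich} and Lemma \ref{tame}.

\section{Geometric results}\label{secgeom}

We keep the exponents \eqref{params}. We first prove an inequality of Szemer\'edi--Trotter type for good pairs, and then use it to count rich hyperplanes. The lemma on pinned distances comes last.

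\subsection{Incidences between points and hyperplanes}
For $x\in\R^2$, let $x^*=\{(a,b):b=x_2-ax_1\}$ be the dual line.

\begin{theorem}[Wang--Wu {\cite[Theorem 1.5]{WW}}]\label{wangwu}
Let $0<t<2$, $t^*=\min\{t,2-t\}$, $0<\epsilon_2<\epsilon_1<1$, $\epsilon>0$ and $C_0\ge1$. There is $c>0$, depending only on these numbers, such that the following holds for every dyadic $\delta\le1$. Let $P\subset B(0,C_0)\subset\R^2$ be a $\delta$-separated set with at most $C_0(r/\delta)^t$ points in any ball of radius $r\in[\delta,1]$. For each $x\in P$ let $\mathcal Q(x)$ be a family of at least $m\geq1$ dyadic $\delta$-squares in $[0,1)^2$, all within distance $C_0\delta$ of $x^*$. Suppose that
\begin{enumerate}
\item[(a)] every ball of radius $r\in[\delta,1]$ meets at most $\gamma(r/\delta)^{t^*}$ squares of $\mathcal Q(x)$;
\item[(b)] every ball of radius $\delta^{\epsilon_1}$ meets at most $C_0\delta^{\epsilon_2}\#\mathcal Q(x)$ squares of $\mathcal Q(x)$.
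\end{enumerate}
Then
$$\#\bigcup_{x\in P}\mathcal Q(x)\ge c\,\delta^{\epsilon+t\epsilon_1/2}\,\delta^{t/2}\gamma^{-1/2}m^{3/2}\,\#P .$$
\end{theorem}

In the language of \cite{WW}, the lines $x^*$ form a Katz--Tao $(\delta,t)$-set. Replacing each square by a nearby $\delta$-ball centered on $x^*$ gives a two-ends shading $Y$ of density $\lambda\approx m\delta$ with $\gamma_{Y,t^*}\lesssim\gamma$.

The planar case of the next proposition is a variant of the incidence estimates of Demeter and O'Regan \cite{DO}, whose rectangular Katz--Tao condition is a close relative of \eqref{good}. For other higher-dimensional results related to the planar Furstenberg theorem, see \cite{CCLLMS} and \cite{Nie}.

\begin{proposition}\label{incidence}
Let $\omega$ be a finite measure on $B\subset\R^d$. Let $H_1,\dots,H_N$ be hyperplanes, not necessarily distinct, with $N\le\delta^{-O(1)}$. Let $Y_1,\dots,Y_N$ be Borel sets. Suppose that, whenever $x\in Y_i$, the pair $(x,H_i)$ is $A$-good for $\omega$ and
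\begin{equation}\label{directions}
\#\{j:x\in Y_j,\ \angle(H_i,H_j)\le v\}\le\gamma(v/\delta)^\beta\qquad\text{for all }v\ge\delta .
\end{equation}
Then
$$I:=\sum_{i=1}^N\omega(Y_i)\lessapprox(A\delta^\alpha N)^{2/3}\big(\gamma\|\omega\|\big)^{1/3}.$$
This holds for every $\alpha\in(0,1)$, with $s=d-1+\alpha$ and $\beta=2\min\{\alpha,1-\alpha\}$.
\end{proposition}

\begin{proof}
In each dyadic $\delta$-cube meeting $B$, choose a point of $B$ that belongs to as many of the $Y_i$ as possible, and move the mass of the cube to that point. This does not decrease $I$, and it changes $A$ by a constant factor. We may therefore assume that $\omega$ has finite support and that the $Y_i$ are nonempty subsets of the support.

\smallskip
\emph{The case $d=2$.} Splitting the lines into four families and rotating each, we may assume that $H_i=\{x_2=a_ix_1+b_i\}$ with $a_i\in[0,1)$ and $|b_i|\lesssim1$. For a square $q\in\mathcal D_\delta$ let $n(x,q)$ be the number of $i$ with $x\in Y_i$ and $(a_i,b_i)\in q$. By pigeonholing there is $n\ge1$ such that the families $\mathcal Q(x)=\{q:n\le n(x,q)<2n\}$ satisfy
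$$I\lessapprox n\int\#\mathcal Q(x)\,d\omega(x).$$
Their union $\mathcal Q$ has at most $N/n$ members. The squares of $\mathcal Q(x)$ lie within $O(\delta)$ of $x^*$. By \eqref{directions}, a ball of radius $r\ge\delta$ meets $\lesssim(\gamma/n)(r/\delta)^\beta$ of them.

We now perform Wolff's two-ends reduction \cite{W95}. Fix a small $\epsilon>0$. Among the dyadic squares $J$ of side $\ell(J)\in[\delta,1]$, let $J(x)$ maximize
$$\ell(J)^{-\epsilon}\,\#\{q\in\mathcal Q(x):q\subset J\},$$
and let $\mathcal Q'(x)$ consist of the squares of $\mathcal Q(x)$ inside $J(x)$. Then $\#\mathcal Q'(x)\gtrsim\delta^\epsilon\#\mathcal Q(x)$. Pigeonholing again, we find $v$, $m\ge1$ and a set $X$ on which $\ell(J(x))=v$ and $\#\mathcal Q'(x)\ge m$, such that
\begin{equation}\label{pigeon}
I\lessapprox\delta^{-\epsilon}nm\,\omega(X).
\end{equation}

Fix $J=(a_0,b_0)+[0,v)^2$ and put $X_J=\{x\in X:J(x)=J\}$ and $\delta'=\delta/v$. The homothety that takes $J$ to $[0,1)^2$ takes $x^*$ to $(\Psi x)^*$, where
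$$\Psi x=\Big(x_1,\ \frac{x_2-a_0x_1-b_0}{v}\Big).$$
Each $x\in X_J$ belongs to some $Y_i$ with $(a_i,b_i)\in J$. Hence $|\Psi x|\lesssim1$, and for $r\ge\delta'$
$$\Psi^{-1}B(\Psi x,r)\subset B(x,4r)\cap H_i^{4rv}.$$
By \eqref{good}, this set has measure $\lesssim Av^\alpha r^{2\alpha}$.

Let $P\subset\Psi X_J$ be maximal subject to having at most $(r/\delta')^{2\alpha}$ points in each dyadic square of side $r\in[\delta',1]$. By maximality, $\Psi X_J$ is covered by dyadic squares that contain at least half the permitted number of points of $P$. Summing over the maximal such squares gives
$$\omega(X_J)\lesssim Av^\alpha(\delta')^{2\alpha}\,\#P .$$
Passing to a fixed proportion of $P$, we may assume that it is $\delta'$-separated.

Apply Theorem \ref{wangwu} at scale $\delta'$ to $P$ and the rescaled families $\mathcal Q'(x)$, with $t=2\alpha$, $\epsilon_1=\epsilon$ and $\epsilon_2=\epsilon^2$. Here $t^*=\beta$. Condition (a) holds with the constant $O(\gamma/n)$, and (b) holds by the choice of $J(x)$. We obtain
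$$\#\{q\in\mathcal Q:q\subset J\}\gtrsim\delta^{2\epsilon}(\delta')^\alpha\Big(\frac n\gamma\Big)^{1/2}m^{3/2}\,\#P\gtrsim\delta^{2\epsilon}\Big(\frac n\gamma\Big)^{1/2}m^{3/2}\,\frac{\omega(X_J)}{A\delta^\alpha}\,.$$
Summing over $J$ and using $\#\mathcal Q\le N/n$, we find that
$$(nm)^{3/2}\omega(X)\lesssim\delta^{-2\epsilon}A\delta^\alpha N\gamma^{1/2}.$$
Raise this to the power $\frac23$ and multiply by $\omega(X)^{1/3}$. Since $\epsilon$ is arbitrary, the planar case follows from \eqref{pigeon}.

\smallskip
\emph{The case $d\ge3$.} Let $\theta_i$ be a unit normal to $H_i$. Let $V$ be a uniformly random two-dimensional subspace, and let $\Pi$ and $\Pi^\perp$ be the orthogonal projections onto $V$ and $V^\perp$. We have
\begin{equation}\label{grass}
\mathbb P\big(|\Pi^\perp y|\le\delta\big)\lesssim\Big(\frac\delta{|y|}\Big)^{d-2},\qquad\mathbb P\big(|\Pi\theta_i\wedge\Pi\theta_j|\le v\big)\lesssim\frac v{\angle(H_i,H_j)}\,.
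\end{equation}
The first bound is standard. By bilinearity, it suffices to prove the second for an orthonormal pair $e,e'$, and we may fix $V$ and let the pair be random. Then $|\Pi e\wedge\Pi e'|=|\Pi e|\,|e'\cdot e''|$, where $e''$ is a unit vector in $V\cap e^\perp$. Given $e$, this is at most $v$ with probability $\lesssim v/|\Pi e|$, and $\mathbb E|\Pi e|^{-1}<\infty$.

Fix $i$ and $x\in Y_i$. Decompose dyadically in $|y-x|$ and use \eqref{grass}, \eqref{good} and \eqref{goodball}. For $\delta\le\rho\le r$ this gives
\begin{multline}\label{slice1}
\mathbb E\,\omega\{y\in B(x,r)\cap H_i^\rho:|\Pi^\perp(y-x)|\le\delta\}\\
\lesssim\sum_{\delta\le u\le2r}\Big(\frac\delta u\Big)^{d-2}Au^{s-1}\min\{u,\rho\}^\alpha\lesssim A\delta^{d-2}(r\rho)^\alpha .
\end{multline}
In the same way, since $\beta\le1$, for $\delta\le v\le1$ we have
\begin{equation}\label{slice2}
\mathbb E\,\#\{j:x\in Y_j,\ |\Pi\theta_i\wedge\Pi\theta_j|\le v\}\lesssim\sum_{v\le u\le2}\frac vu\,\gamma\Big(\frac u\delta\Big)^\beta\lessapprox\gamma\Big(\frac v\delta\Big)^\beta .
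\end{equation}
Apply Chebyshev's inequality to each dyadic choice of $r,\rho,v$. With probability at least $\frac12$ we have $|\Pi\theta_i|\gtrsim1$, and the final bounds in \eqref{slice1} and \eqref{slice2} hold without the expectation for all $r,\rho,v$, at the cost of a power of $\log(1/\delta)$. Let $Y_i^V$ be the set of $x\in Y_i$ for which this event occurs. We fix $V$ such that $\sum_i\omega(Y_i^V)\ge I/2$ and $\Pi$ is injective on the support of $\omega$. We discard those $i$ for which $Y_i^V$ is empty.

Partition $V^\perp$ into cubes of diameter $\delta$. This partitions $\R^d$ into slabs $\Sigma$ parallel to $V$, of which $O(\delta^{2-d})$ meet $B$. Given $\Sigma$, choose $z\in\Sigma\cap V^\perp$ and consider, in the plane $V$,
$$\text{the measure }\Pi_*(\omega|_\Sigma),\qquad\text{the lines }(H_i-z)\cap V,\qquad\text{the sets }\Pi(Y_i^V\cap\Sigma).$$
Each set lies within $O(\delta)$ of its line, because $|\Pi\theta_i|\gtrsim1$. The angle between the $i$-th and $j$-th lines is at least $|\Pi\theta_i\wedge\Pi\theta_j|$. So the hypotheses of the planar case hold at a scale $\approx\delta$, with constants $\lessapprox A\delta^{d-2}$ and $\lessapprox\gamma$ in place of $A$ and $\gamma$. By the planar case and H\"older's inequality,
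\[
I\lessapprox(A\delta^{d-2+\alpha}N)^{2/3}\gamma^{1/3}\sum_\Sigma\omega(\Sigma)^{1/3}\lesssim(A\delta^\alpha N)^{2/3}\big(\gamma\|\omega\|\big)^{1/3}.\qedhere
\]
\end{proof}

\subsection{Rich hyperplanes}\label{secrich}
Proposition \ref{incidence} forces the slopes of the rich hyperplanes through a typical point to cluster in a few cubes. When $\kappa\le\frac12$, which is always the case in the plane, it is enough to count the slopes in those cubes. When $\kappa>\frac12$ we also use a high--low decomposition, in the spirit of Guth, Solomon and Wang \cite{GSW}.

\begin{proof}[Proof of Proposition \ref{rich}]
Dividing $\omega$ by $A$, we may take $A=1$. We may also assume that a good pair exists. Then $\|\omega\|\lesssim1$ by \eqref{goodball}, and $T\omega\lesssim\delta^{-\kappa}$ by \eqref{good}. The set where $S\omega<1$ contributes $O(1)$ to the norm.

For dyadic $1\le\lambda\lesssim\delta^{-\kappa}$ let $W=\{H\in\Omega:\lambda\le S\omega(H)<2\lambda\}$, and assume that $|W|>0$. Some translate of $\delta\mathbb Z^d$ meets $W$ in $N\ge\delta^{-d}|W|$ points $H_i=(a_i,b_i)$. As there are $O(\log(1/\delta))$ values of $\lambda$, it suffices to prove that
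\begin{equation}\label{goal}
\lambda^p\delta^dN\lessapprox\delta^{-3p\eta/2}.
\end{equation}
Let $Y_i$ be the set of $x$ for which $(x,H_i)$ is good, and put
$$I=\sum_i\omega(Y_i)\approx\lambda\delta N,\qquad L=\delta^{-\kappa}/\lambda .$$
Note that $\delta^\alpha N\approx LI$. Choose $m\ge1$ so that the set $X$ of points lying in at least $m$ and fewer than $2m$ of the $Y_i$ satisfies
$$m\,\omega(X)\le I\lessapprox\sum_i\omega(Y_i\cap X).$$

Set $\gamma=\delta^\eta mL^{-2}$. Call a dyadic cube $\tau\subset[0,1)^{d-1}$ of side $v\ge\delta$ \emph{heavy} for $x\in X$ if
$$\#\{i:x\in Y_i,\ a_i\in\tau\}>\gamma(v/\delta)^\beta .$$
Let $Y_i'$ be the set of $x\in Y_i\cap X$ for which no heavy cube contains $a_i$. These sets satisfy \eqref{directions} with the constant $O(\gamma)$; they are empty if $\gamma<1$. Proposition \ref{incidence}, applied to $\omega|_X$, gives
$$\sum_i\omega(Y_i')\lessapprox(LI)^{2/3}\big(\delta^\eta L^{-2}I\big)^{1/3}=\delta^{\eta/3}I .$$
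So most incidences in $X$ come from heavy cubes. Let $\omega_\tau$ be the restriction of $\omega$ to the set of $x\in X$ for which $\tau$ is heavy. By pigeonholing there is a side length $v=M\delta$, with $1\le M\le\delta^{-1}$, such that
\begin{equation}\label{heavy}
\lambda\delta N\lessapprox\sum_{\tau\in\mathcal D_v}\ \sum_{i:\,a_i\in\tau}\omega_\tau(H_i^\delta).
\end{equation}
From now on $\tau$ ranges over cubes of this size. At most $n:=2m/(\gamma M^\beta)$ of them are heavy for any one point. Thus $n\ge1$ and $\sum_\tau\|\omega_\tau\|\lesssim n$. Since $nM^\beta=2\delta^{-\eta}L^2$, we have
\begin{equation}\label{cluster}
nM^{\beta t}\le(2\delta^{-\eta}L^2)^t\qquad\text{for every }t\ge1.
\end{equation}

\smallskip
\emph{The case $\kappa\le\frac12$.} The points $(a_i,b_i)$ lie in a translate of $\delta\mathbb Z^d$, so each $x$ belongs to $H_i^\delta$ for $O(M^{d-1})$ indices with $a_i\in\tau$. Here $\beta=2\kappa$, and we apply \eqref{cluster} with $t=\frac{p-1}2=\frac{d-1}{2\kappa}\ge1$. By \eqref{heavy},
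$$\lambda\delta N\lessapprox nM^{d-1}\lesssim\delta^{-p\eta/2}L^{p-1}=\delta^{-p\eta/2}\delta^{1-d}\lambda^{1-p}.$$
This implies \eqref{goal}.

\smallskip
\emph{The case $\kappa>\frac12$.} Since $\kappa<\frac{d-1}d$, we now have $d\ge3$. Let $\psi\in C_c^\infty(\R)$ be nonnegative and equal to $1$ on $[-3d,3d]$, and put
$$f_\tau(a,b)=\delta^{-1}\int\psi\Big(\frac{b+a\cdot\bar x-x_d}\delta\Big)\,d\omega_\tau(x).$$
The cubes $q_i=(a_i,b_i)+[0,\delta)^d$ are disjoint, and $f_\tau\ge\delta^{-1}\omega_\tau(H_i^\delta)$ on $q_i$. So \eqref{heavy} gives
\begin{equation}\label{smooth}
\lambda\delta^dN\lessapprox\sum_\tau\sum_{i:\,a_i\in\tau}\int_{q_i}f_\tau .
\end{equation}
Choose $\chi\in C_c^\infty(-\frac12,\frac12)$ with integral $1$ and with vanishing moments of orders $1,\dots,d$. Then $|1-\widehat\chi(\xi)|^2\lesssim|\xi|^{d-1}$. Let $f_\tau^{\rm lo}$ be the convolution of $f_\tau$ with $\bar\delta^{-1}\chi(\cdot/\bar\delta)$ in the variable $b$, and let $f_\tau^{\rm hi}=f_\tau-f_\tau^{\rm lo}$. On $q_i$ we have
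$$|f_\tau^{\rm lo}|\lesssim U\omega(H_i)\lesssim\delta^{\eta^2}\lambda,$$
by the definition of $S\omega$. The contribution of $f^{\rm lo}_\tau$ to \eqref{smooth} can therefore be absorbed into the left-hand side. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{high}
\lambda^2\delta^dN\lessapprox\sum_\tau\int_{3\tau}\int_\R|f_\tau^{\rm hi}|^2\,db\,da,
\end{equation}
where $3\tau$ is the concentric cube of side $3v$.

The Fourier transform of $f_\tau^{\rm hi}$ in $b$ is $(1-\widehat\chi(\bar\delta\xi))\,\widehat\psi(\delta\xi)\,\widehat{\omega_\tau}(-\xi a,\xi)$. The substitution $\zeta=(-\xi a,\xi)$ has Jacobian $|\xi|^{d-1}$. Using Plancherel's theorem and the decay of $\widehat\psi$, we get
\begin{equation}\label{plancherel}
\int_{3\tau}\int_\R|f_\tau^{\rm hi}|^2\,db\,da\lesssim\bar\delta^{\,d-1}\sum_{j\ge0}2^{-2dj}\int_{2^j\Gamma}|\widehat{\omega_\tau}(\zeta)|^2\,d\zeta .
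\end{equation}
Here $\Gamma=\{\zeta:|\zeta_d|\le\delta^{-1},\ |\bar\zeta+\zeta_da_\tau|\le2dM\}$ and $a_\tau$ is the center of $\tau$. This symmetric convex body has volume $\approx M^{d-1}\delta^{-1}$, and its polar body satisfies
$$\Gamma^\circ\subset\{y:|\bar y|\le M^{-1},\ |y_d-a_\tau\cdot\bar y|\le\delta\}.$$
The indicator of $2^j\Gamma$ is majorized by the Fourier transform of a function of size $O(2^{dj}|\Gamma|)$ supported in $2^{-j}\Gamma^\circ\subset\Gamma^\circ$. Hence
$$\int_{2^j\Gamma}|\widehat{\omega_\tau}|^2\lesssim2^{dj}|\Gamma|\int\omega(x+\Gamma^\circ)\,d\omega_\tau(x).$$
If $\tau$ is heavy for $x$, then $x\in Y_i$ for some $i$ with $a_i\in\tau$. For this $i$ we have $x+\Gamma^\circ\subset B(x,C/M)\cap H_i^{C\delta}$, so \eqref{good} gives $\omega(x+\Gamma^\circ)\lesssim M^{1-s}\delta^\alpha$. Thus \eqref{plancherel} is $\lesssim\bar\delta^{\,d-1}\delta^{-\kappa}M^\kappa\|\omega_\tau\|$, and \eqref{high} becomes
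$$\lambda^2\delta^dN\lessapprox\delta^{-(d-1)\eta}\,\delta^{d-1-\kappa}\,nM^\kappa .$$

Finally take $t=\frac{p-2}2$ in \eqref{cluster}. This is allowed because $p>d+1\ge4$. Since $\beta=2\alpha$, we have $\beta t=\alpha(p-2)>\frac{d-1}d>\kappa$. As $\kappa(p-2)=d-1-\kappa$, it follows that
$$nM^\kappa\lesssim\delta^{-p\eta/2}L^{p-2}=\delta^{-p\eta/2}\,\delta^{-(d-1-\kappa)}\lambda^{2-p}.$$
The last two displays give \eqref{goal}.
\end{proof}

\subsection{A lemma on pinned distances}\label{secpinned}
Lemma \ref{tame} rests on a localized version of the pinned distance estimate of Peres and Schlag \cite{PS}. We give a direct proof.

\begin{proof}[Proof of Lemma \ref{tame}]
Let $w\le u$ be dyadic and let $Q\in\mathcal D_w$. We claim that
\begin{equation}\label{pinned}
\int_{Q^u}\|\pi^x_*(\mu|_Q)\|_2^2\,d\mu(x)\lesssim(uw)^{s_0-1}\mu(Q).
\end{equation}
To prove this we may translate so that $0\in Q$. The Fourier transform of $\pi^x_*(\mu|_Q)$ at $\xi\in\R$ has the same modulus as
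$$\Phi_\xi(x)=\int_Qe^{4\pi i\xi x\cdot y}\,e^{-2\pi i\xi|y|^2}\,d\mu(y).$$
Trivially $\int_{Q^u}|\Phi_\xi|^2\,d\mu\lesssim(uw)^{s_0}\mu(Q)$. This handles the range $|\xi|\le(uw)^{-1}$.

For larger $\xi$, take a Schwartz function $\varphi$ such that $|\varphi|\ge1$ on $B(0,2d)$ and $\widehat\varphi$ has compact support. The function $\varphi(x/u)\Phi_\xi(x)$ has Fourier support in a ball of radius $O(|\xi|w)$. It is therefore unchanged by convolution with a Schwartz kernel at scale $(|\xi|w)^{-1}$, and the Frostman condition gives
\begin{align*}
\int_{Q^u}|\Phi_\xi|^2\,d\mu&\lesssim(|\xi|w)^{d-s_0}\int|\varphi(x/u)\Phi_\xi(x)|^2\,dx\\
&\lesssim(|\xi|w)^{d-s_0}u^d\,(\mu\times\mu)\big\{(y,y')\in Q\times Q:|y-y'|\le C(|\xi|u)^{-1}\big\}\\
&\lesssim(uw)^{d-s_0}|\xi|^{d-2s_0}\mu(Q).
\end{align*}
Since $2s_0>d+1$, we can integrate over $|\xi|>(uw)^{-1}$, and \eqref{pinned} follows from Plancherel's theorem.

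Summing \eqref{pinned} over $Q$, and then over $u$ and $w$, we obtain
$$\int\sum_{w\le u\le4}(uw)^{1-s}\mathcal E_\mu(x;u,w)\,d\mu(x)\lesssim\sum_{w\le u\le4}(uw)^{s_0-s}\|\mu\|\lesssim\|\mu\| .$$
Hence, for some $K=K(d,s,s_0)$, the integrand is at most $K$ on a set carrying at least half the mass of $\mu$. Let $\mu_0$ be the restriction of $\mu$ to this set. We have $\mathcal E_{\mu_0}\le\mathcal E_\mu$, and for $x\in B$ these quantities do not change when $u$ or $w$ increases beyond $4$. So $\mu_0$ is $K$-tame. The measure $\mu-\mu_0$ satisfies the hypothesis of the lemma and has mass at most $\frac12\|\mu\|\le\frac12$. Iteration gives the decomposition.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

The examples in \cite{Fal} and \cite{CIMP} resemble a $d$-dimensional lattice at a sequence of scales. Ours has lattice structure in only one coordinate, so that the rotations of the other $d-1$ coordinates also produce congruent frameworks.

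Put $\alpha=s-d+1\in(0,1)$. Choose positive integers $b_j$ growing so fast that $b_{j-1}/b_j\to0$ and $a_j:=\lfloor\alpha b_j\rfloor-j>b_{j-1}$. Let $X$ be the compact set of all sums $\sum_{n\ge1}\varepsilon_n2^{-n}$ in which $\varepsilon_n\in\{0,1\}$, and $\varepsilon_n=0$ whenever $a_j<n\le b_j$ for some $j$. The dimension of such a set is the lower density of the unrestricted digits \cite[Chapter 1]{BP}, which here is $\alpha$. Therefore
$$E=[0,1]^{d-1}\times X$$
has dimension $s$. For each $j$, the set $X-X$ lies within $2^{-b_j}$ of $2^{-a_j}\mathbb Z$, so it is covered by $O(2^{a_j})$ intervals of length $2^{-b_j}$.

Given $\bm x\in E^{k+1}$, write $x^{i+1}-x^1=(y^i,t^i)$ with $y^i\in\R^{d-1}$ and $t^i\in X-X$, for $1\le i\le k$. The vector $f_G(\bm x)$ is a Lipschitz function of the $y^i$ and the $t^i$. It does not change when the same element of $O(d-1)$ is applied to all the $y^i$. By the Gram--Schmidt process, we may thus assume that $y^i$ lies in the span of the first $i$ coordinate vectors for each $i\le d-2$. The tuple $(y^1,\dots,y^k)$ then ranges over a bounded subset of a linear space of dimension
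$$l=k(d-1)-\binom{d-1}2 .$$
It follows that $\Delta(G,E^{k+1})$ is covered by $O(2^{ka_j+lb_j})$ sets of diameter $O(2^{-b_j})$. Since
$$2^{ka_j+lb_j}\,2^{-b_j(k\alpha+l)}=2^{k(a_j-\alpha b_j)}\le2^{-kj}\longrightarrow0,$$
we have $\mathcal H^{k\alpha+l}(\Delta(G,E^{k+1}))=0$. Finally, $k\alpha+l=ks-\binom{d-1}2$, and for $s=s_k$ this number is $dk-\binom d2$, the rank of an infinitesimally rigid graph. This proves Theorem \ref{sharp}. \qed

\end{document}
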